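# On Schrödinger operators with rough potentials and point interactions in almost every electric field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Stark operators
$$H_F=-\frac{d^2}{dx^2}-Fx+V$$
on the line, assuming no smoothness, decay, periodicity or randomness of $V$. We prove that if $V$ is bounded, or only uniformly locally in $L_p$ for some $p>1$, then for almost every $F>0$ the spectrum of $H_F$ is purely absolutely continuous and fills the real line. For point interactions this fails, and we find the optimal universal threshold for delocalization. If $V=\sum g_n\delta(x-n)$, where $(g_n)$ is any bounded real sequence of mean square $\sigma^2$, then $H_F$ has no eigenvalues for almost every $F>\sigma^2/2$; the constant $1/2$ cannot be lowered. In particular, the periodic Kronig–Penney model with coupling $\lambda$ has purely continuous spectrum for almost every $F>\lambda^2/2$. This confirms, for almost every strong field, the delocalization predicted by Ao in 1990.

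## 1. Introduction

Let $V$ be a real, locally finite measure on the line such that
$$|V|([x,x+1])\le C(1+|x|)^{1/8},\tag{1.1}$$
and let
$$H_F=-\frac{d^2}{dx^2}-Fx+V,\qquad F>0.\tag{1.2}$$
Locally integrable functions are identified with measures, and the atoms of $V$ are $\delta$-interactions. We ask whether $V$ can keep a particle from being carried away by the electric field $F$.

Point interactions idealize narrow bumps, and the idealization is a delicate one. Golovaty and Hryniv [16] showed that a $\delta'$-like bump $\varepsilon^{-2}\Psi(x/\varepsilon)$ turns into an opaque wall as $\varepsilon\to0$ unless $\Psi$ is resonant. One reason they give for studying such models is that point interactions display phenomena which regular potentials do not. Their example is a lattice in an electric field. There, $\delta'$-interactions destroy the absolutely continuous spectrum [3, 13], whereas smooth potentials with bounded derivatives leave it intact [4]. What happens between these extremes is only partly understood.

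For a given field, boundedness of $V$ guarantees nothing. Christ and Kiselev [8] proved that the absolutely continuous spectrum survives if $V$ is Hölder continuous of order greater than $1/2$, or decays faster than $x^{-1/4}$ on the power scale (see also [19]). They also constructed potentials on the borderline of both conditions for which the spectrum is purely singular. Excluding embedded singular spectrum requires still more: Naboko and Pushnitskii [20] produced dense point spectrum with potentials decaying almost as $x^{-1/2}$. For periodic $V$, Perelman [21, 22] proved the stability of the absolutely continuous spectrum under a nearly optimal regularity condition, which just fails for $\delta$-interactions.

The critical case is thus the Kronig–Penney potential $V=\lambda\sum\delta(x-n)$. Berezhkovskii and Ovchinnikov [5] argued that it localizes the particle in every field. Ao [2] and Borysowicz [6] predicted instead a transition governed by the size of $F/\lambda^2$, and Ao and Buslaev [7] pointed to a role of the arithmetic of $F$. Frank and Larson [14] proved that for $F\in\pi^2\mathbb Q$ the spectrum is absolutely continuous away from a discrete set, and left the other fields open. For independent centred random couplings of variance $\lambda^2$, refining the work of Delyon, Simon and Souillard [10], they located a transition from pure point to continuous spectrum at $F=\lambda^2/2$.

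In this paper we fix an arbitrary potential and discard a null set of fields. The answer is then expressed through the quantity
$$Q_\tau(x_1,x_2)=\iint_{(x_1,x_2]^2}\frac{e^{-\tau|x-x'|}}{\sqrt{xx'}}\,|V|(dx)\,|V|(dx').$$
We call $V$ *regular* if, for some $\alpha>0$,
$$Q_\tau(Y,2Y)=O(Y^{-\alpha})\quad\text{as }Y\to\infty,\qquad \tau=Y^{1/8}.\tag{1.3}$$
By Hölder's inequality, this holds whenever $\sup_x\int_x^{x+1}|V|^p<\infty$ for some $p>1$. Our first result (theorem 4.2) is that *for every regular $V$ and almost every $F$, the spectrum of $H_F$ is purely absolutely continuous and equals $\mathbb R$*. The counterexamples of [8, 20] are therefore confined to a null set of fields. They also show that this null set cannot be dispensed with.

To cover point interactions, we put
$$\sigma^2=\lim_{\tau\to\infty}\ \limsup_{X\to\infty}\frac{Q_\tau(1,X)}{\log X}.\tag{1.4}$$
For $V=\sum g_n\delta(x-n)$ this equals $\limsup(\log X)^{-1}\sum_{1\le n\le X}g_n^2/n$. Our second result (theorem 5.3) is that *$H_F$ has no eigenvalues for almost every $F>\sigma^2/2$*. The threshold of the random model is thus valid for every sequence of couplings, including the constant one.

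The difficulty is that singular spectrum lives on a null set of energies, which estimates averaged over $E$ do not see. The usual remedy is spectral averaging over a local perturbation, but a change of $F$ alters the equation all the way to infinity. We use instead a mismatch of scales. Let $A$ be the inverse transmission amplitude across $[Y,2Y]$. For complex $F$, the function $\log|A|$ is pluriharmonic and, after a small correction, nonnegative. At height $\operatorname{Im}F=LY^{-3/2}$, it is therefore insensitive to energy shifts smaller than $\eta=LY^{-1/2}$. The spectral measure, viewed at resolution $\eta$, is in turn insensitive to field shifts smaller than $\eta^3=L^3Y^{-3/2}$. Averaging alternately in $E$ and $F$ increases $L$, until $A$ can be computed by perturbation theory.

Several ingredients are borrowed. The use of the positivity and harmonicity of $\log|A|$ goes back to Deift and Killip [9], and was applied to Stark operators in [19]. Denisov [11] used analyticity in a coupling constant to obtain results for almost all of its values. The expansion of $A$ is due to Jost and Pais [18], and lemma 2.3 is a standard criterion in the spirit of [15, 17]. To our knowledge, the alternating averaging and both theorems are new.

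Our results have limits. We do not prove localization in the periodic Kronig–Penney model for $F<\lambda^2/2$. We do not decide whether its continuous spectrum for $F>\lambda^2/2$ is singular, and we do not identify the exceptional fields.

Section 2 collects facts about solutions and resolvents, and section 3 studies $A$ for complex fields. The two theorems are proved in sections 4 and 5. In section 6 we apply them to lattices of bumps and of point interactions.

*Notation.* A solution of
$$-\psi''-Fx\psi+V\psi=E\psi\tag{1.5}$$
is a locally absolutely continuous function satisfying (1.5) in the sense of distributions. Its derivative has locally bounded variation and is taken right-continuous. We write $W(f,g)=fg'-f'g$ and, for $x\ge1$,
$$\Phi(x)=\bigl(x^{1/4}\psi(x),\,x^{-1/4}\psi'(x)\bigr).$$
The letters $C,c$ denote positive constants, $f\asymp g$ means $cg\le f\le Cg$, and $\|\cdot\|$ is the $L_2$-norm.

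## 2. Solutions and Resolvents

If $\psi$ and $\tilde\psi$ solve (1.5) with parameters $(F,E)$ and $(\tilde F,\tilde E)$, possibly complex, then
$$W(\psi,\tilde\psi)'=\bigl((F-\tilde F)x+E-\tilde E\bigr)\psi\tilde\psi,\qquad \bigl(\operatorname{Im}\bar\psi\psi'\bigr)'=-\operatorname{Im}(Fx+E)\,|\psi|^2.\tag{2.1}$$

**Lemma 2.1.** *Let $F$ range over a compact subset of $(0,\infty)$ and $E$ over a bounded subset of $\mathbb C$.*

*(a) If $\psi$ solves (1.5) on $(x,x+1)$ with $x\ge1$, then $|\Phi(x)|^2\le Cx^{1/2}\int_x^{x+1}|\psi|^2$.*

*(b) If $\psi$ is a square integrable solution on $(-\infty,-b)$ with $b\ge0$, then*
$$\int_{-\infty}^{-b-1}\bigl(|\psi'|^2+|x||\psi|^2\bigr)\le C\int_{-\infty}^{-b}|\psi|^2 .$$

**Proof.** (a) Put $\kappa=\sqrt{Fx}$. On $(x,x+1)$ the equation reads $\psi''+\kappa^2\psi=\rho\psi$, where the measure $\rho$ has total variation $O(x^{1/8})=o(\kappa)$. By Gronwall's inequality,
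$$\psi(t)=\psi(x)\cos\kappa(t-x)+\kappa^{-1}\psi'(x)\sin\kappa(t-x)+o\bigl(x^{-1/4}|\Phi(x)|\bigr).$$
This gives the claim for large $x$. For bounded $x$, it follows from the equivalence of norms on the two-dimensional space of solutions.

(b) For a real Lipschitz function $\chi$ with compact support in $(-\infty,-b]$ and $f=\chi\psi$, we have
$$\int|f'|^2+\int|f|^2dV-\int(Fx+\operatorname{Re}E)|f|^2=\int\chi'^2|\psi|^2 .$$
By (1.1) and the Sobolev inequality on unit intervals,
$$\int|f|^2d|V|\le\tfrac12\int|f'|^2+C\int(1+|x|)^{1/4}|f|^2.$$
It remains to let $\chi$ increase to $1$ on $(-\infty,-b-1]$, keeping $|\chi'|\le1$. $\square$

Part (a) implies that, for large $X$,
$$\int_X^{2X}|\Phi|^2\,dx\le CX^{1/2}\int_X^\infty|\psi|^2.\tag{2.2}$$
Since $|W(\psi,\tilde\psi)|\le|\Phi||\tilde\Phi|$, the Wronskian of two solutions that are square integrable near $+\infty$ tends to zero along a sequence, even if their parameters differ. By (b), the same holds at $-\infty$. Both endpoints are therefore limit point, and $H_F$ is self-adjoint on its maximal domain; see [12] for the Weyl theory with measure coefficients.

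Fix a real $\varphi\in L_2(\mathbb R)$ supported in $[-b,b]$, $b\ge1$. Let $\mu_F$ be its spectral measure for $H_F$, and set
$$w_\eta(F,E)=\int\frac{\eta\,d\mu_F(t)}{(t-E)^2+\eta^2}.$$
If $\psi=(H_F-E-i\eta)^{-1}\varphi$, then $w_\eta=\operatorname{Im}\int\varphi\psi=\eta\|\psi\|^2$.

**Lemma 2.2.** *Let $F,\tilde F$ lie in a compact subset of $(0,\infty)$, $E$ in a bounded interval, and $0<\eta\le1$. If $|F-\tilde F|\le\eta^3$, then $w_\eta(F,E)\le Cw_\eta(\tilde F,E)$.*

**Proof.** Let $\psi$ be as above and $N(x)=\int_x^\infty|\psi|^2$. For $x>b$, (2.1) and lemma 2.1(a) give
$$\eta N(x)=\operatorname{Im}\bar\psi\psi'(x)\le Cx^{1/2}\bigl(N(x)-N(x+1)\bigr).$$
Iteration yields $N(x)\le Ce^{-c\eta\sqrt x}\|\psi\|^2$. Together with lemma 2.1(b), this shows that
$$\int|x||\psi|^2\le C\eta^{-2}\|\psi\|^2=C\eta^{-3}w_\eta(F,E).$$
Let $\tilde\psi$ correspond to $\tilde F$. Integrating the derivative of $W(\psi,\tilde\psi)$ over the line, we obtain
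$$\int\varphi(\psi-\tilde\psi)=(F-\tilde F)\int x\psi\tilde\psi.$$
Hence the two values $w,\tilde w$ of $w_\eta$ satisfy $|w-\tilde w|\le C\sqrt{w\tilde w}$, so they are comparable. $\square$

For large $x$ we use the WKB functions
$$k=\sqrt{Fx+E},\qquad e_\pm=k^{-1/2}\exp\Bigl(\pm i\int^xk\Bigr).$$
They satisfy $W(e_-,e_+)=2i$ and $e_\pm''=(q-k^2)e_\pm$, where $q=5F^2/(16k^4)$. Equation (1.5) is a perturbation of the latter equation by the measure
$$U=V-q\,dx.$$

Let $F$ and $E$ be real. The *amplitude* of a real solution is $a=W(e_-,\psi)/2i$. Then $(\psi,\psi')=2\operatorname{Re}\,a(e_+,e_+')$, so $|a|\asymp|\Phi|$ for $x\ge x_0$, with $x_0$ sufficiently large. Define
$$\Lambda(x_1,x_2)=\Lambda(x_1,x_2;F,E)=\sup_\psi\Bigl|\log\frac{|a(x_2)|}{|a(x_1)|}\Bigr|,$$
the supremum being taken over nonzero real solutions. This function obeys the triangle inequality. Since $da=-\frac i2e_-\psi\,dU$, we also have
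$$\Lambda(x_1,x_2)\le Cx_1^{-3/8}\quad\text{if }0\le x_2-x_1\le1.\tag{2.3}$$

**Lemma 2.3.** *If $\sup_{x\ge x_0}\Lambda(x_0,x;F,E)<\infty$, then $E$ belongs to the spectrum of $H_F$ and $\limsup_{\eta\to0}w_\eta(F,E)<\infty$.*

**Proof.** By assumption, the matrices propagating $\Phi$ at energy $E$ between any two points of $[1,\infty)$ are uniformly bounded. Take a nonzero real solution $\psi$ and a nonzero $\chi\in C_0^\infty(1,2)$, and put $f=\chi(\cdot/X)\psi$. Then $\|(H_F-E)f\|\le CX^{-1/4}$, while $\|f\|\ge cX^{1/4}$ by lemma 2.1(a). This proves the first claim.

Now let $\psi=(H_F-E-i\eta)^{-1}\varphi$. On $(b,\infty)$, the term $i\eta$ perturbs the system for $\Phi$ by a matrix of norm $\eta x^{-1/2}$. Gronwall's inequality gives $|\Phi(x)|\asymp|\Phi(b)|$ for $b\le x\le\eta^{-2}$. By lemma 2.1(a), for small $\eta$,
$$c|\Phi(b)|^2\le\eta\|\psi\|^2=w_\eta\le\|\varphi\|\,\|\psi\|_{L_2(-b,b)}\le C\bigl(1+|\Phi(b)|\bigr).$$
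The last inequality comes from solving the inhomogeneous equation backwards from $b$. Thus $\Phi(b)$ and $w_\eta$ stay bounded. $\square$

## 3. Complex Fields

Fix $0<F_1<F_2$ and $K\ge2$. Let $Y$ be large and $Y\le x_1<x_2\le KY$. We let the parameters vary in the set
$$\Omega=\Bigl\{\tfrac12F_1\le\operatorname{Re}F\le2F_2,\ \ |\operatorname{Re}E|\le Y^{4/5},\ \ 0\le\operatorname{Im}F\le Y^{-1/5},\ \ |\operatorname{Im}E|\le\tfrac12Y\operatorname{Im}F\Bigr\}.$$
Its subset where $F_1\le\operatorname{Re}F\le F_2$ and $|\operatorname{Re}E|\le Y^{3/4}$ is denoted by $\Omega_0$. In $\Omega$, for $x\in[x_1,x_2]$,
$$k^2=(1+o(1))\,x\operatorname{Re}F,\qquad \tfrac12x\operatorname{Im}F\le\operatorname{Im}k^2\le\tfrac32x\operatorname{Im}F.\tag{3.1}$$
Here and below, $o(1)$ refers to $Y\to\infty$ and is uniform in $x_1,x_2,F,E$.

Let $\psi_-$ be the solution with the Cauchy data of $e_-$ at $x_1$, and $\psi_+$ the solution with the Cauchy data of $e_+$ at $x_2$. Set
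$$A=\frac{W(\psi_-,\psi_+)}{2i},\qquad u(F,E)=\log|A|-\operatorname{Re}\int_{(x_1,x_2]}\frac{i}{2k}\,dV.$$

For real parameters, $\psi_+$ has at $x_1$ the Cauchy data of $Ae_++A'e_-$ for some number $A'$, and (2.1) gives $|A|^2-|A'|^2=1$. A real solution with $a(x_2)=z$ has $a(x_1)=zA+\overline{zA'}$. Consequently $u=\log|A|\ge0$ and $\Lambda(x_1,x_2)=\log(|A|+|A'|)$, whence
$$\Lambda(x_1,x_2)\le u+\log2,\qquad \Lambda(x_1,x_2)\le u+\sqrt{2u}.\tag{3.2}$$

**Lemma 3.1.** *The function $u$ is pluriharmonic near $\Omega$, and on $\Omega$*
$$u\ge-C-Cx_2^{3/2}\operatorname{Im}F.\tag{3.3}$$
*If $(F,E)\in\Omega$ is real and $0\le y\le Y^{-1/5}$, then*
$$u(F,E)\le u(F+iy,E)+Cx_2^{3/2}y.\tag{3.4}$$
*For large $Y$, the constant $C$ does not depend on $K$.*

**Proof.** For $m_1,m_2$ in the upper half-plane, let $f_\pm$ be the solutions with
$$f_-(x_1)=1,\quad f_-'(x_1)=-m_1,\qquad f_+(x_2)=1,\quad f_+'(x_2)=m_2,$$
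and let $D=W(f_-,f_+)$. Suppose that $\operatorname{Im}(Fx+E)\ge0$ on $[x_1,x_2]$. By (2.1), the ratio $m=f_+'(x_1)/f_+(x_1)$ satisfies $|f_+(x_1)|^2\operatorname{Im}m\ge\operatorname{Im}m_2$. Since $D=f_+(x_1)(m+m_1)$, and symmetrically at $x_2$, we obtain
$$|D|^2\ge4\operatorname{Im}m_1\operatorname{Im}m_2,\qquad \Bigl|\frac{\partial\log D}{\partial m_j}\Bigr|\le\frac1{\operatorname{Im}m_j}.\tag{3.5}$$

Now $A=\frac1{2i}e_-(x_1)e_+(x_2)D$, where $D$ is evaluated at
$$m_1=\Bigl(ik+\frac{F}{4k^2}\Bigr)(x_1),\qquad m_2=\Bigl(ik-\frac{F}{4k^2}\Bigr)(x_2).\tag{3.6}$$
By (3.1), $\operatorname{Im}m_j=(1+o(1))|k(x_j)|$. Moreover,
$$|e_-(x_1)e_+(x_2)|=|k(x_1)k(x_2)|^{-1/2}\exp\Bigl(-\int_{x_1}^{x_2}\operatorname{Im}k\Bigr).$$
Both $\int\operatorname{Im}k$ and $|\operatorname{Re}\int\frac i{2k}dV|$ are at most $Cx_2^{3/2}\operatorname{Im}F$. Hence $A\neq0$, so $u$ is pluriharmonic, and (3.3) holds.

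To prove (3.4), freeze $m_1,m_2$ at their values (3.6) for the real pair $(F,E)$. As a function of the field, $D$ is then entire, of order at most $1/2$ by Gronwall's inequality. By (3.5), it has no zeros in the closed upper half-plane. It is therefore a Hadamard product of genus zero, and the modulus of each factor increases when the field moves from $F$ to $F+iy$.

Replacing $m_1,m_2$ by their values at $F+iy$ changes $\log|D|$ by $O(y)$, again by (3.5). The remaining terms of $u$ change by $O(x_2^{3/2}y)$. $\square$

For $1\le\tau\le Y^{1/8}$, put
$$y_*=6\sqrt{F_2}\,\tau Y^{-1/2},\qquad Q^*=Q_\tau(x_1,x_2)+Y^{-10/9}(x_2-x_1+1).$$

**Lemma 3.2.** *For large $Y$,*
$$|u|\le\frac{1+o(1)}{8\operatorname{Re}F}\,Q^*\quad\text{on }\Omega\cap\{\operatorname{Im}F\ge y_*\},\tag{3.7}$$
*and the function $v=u+Q^*/F_1$ is nonnegative on $\Omega_0$.*

**Proof.** If $\operatorname{Im}F\ge y_*$, then $\operatorname{Im}k\ge\tau$ on $[x_1,x_2]$ by (3.1). The kernel $G(x,x')=\frac i2e_-(\min(x,x'))\,e_+(\max(x,x'))$ thus satisfies
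$$G(x,x)=\frac i{2k(x)},\qquad |G(x,x')|\le\frac{e^{-\tau|x-x'|}}{2|k(x)k(x')|^{1/2}}.$$
All integrals below are over $(x_1,x_2]$. By (1.1),
$$\sup|G|\le CY^{-1/2},\qquad \epsilon:=\sup_x\int|G(x,x')|\,|U|(dx')\le CY^{-3/8},\qquad \int d|U|\le CY^{1/8}(x_2-x_1+1).$$

Replace $U$ by $sU$, $0\le s\le1$, so that $A(0)=1$. Since $\epsilon<1$, we have $A(s)\ne0$: otherwise $\psi_+$ would solve $\psi_+=-s\int G\psi_+\,dU$. Differentiating the Wronskian gives
$$\frac{dA}{ds}=\frac i2\int\psi_-\psi_+\,dU=A\int G_s(x,x)\,dU,$$
where the Green function $G_s$ solves $G_s=G-s\int G\,G_s\,dU$. We insert its Neumann series and integrate in $s$. This yields the Jost–Pais expansion
$$\log A=\sum_{n\ge1}\frac{(-1)^{n-1}}n\int\!\cdots\!\int G(t_1,t_2)\cdots G(t_n,t_1)\,dU(t_1)\cdots dU(t_n).$$

The $n$th integral is bounded by $\epsilon^{n-1}\sup|G|\int d|U|$. The terms with $n\ge3$ therefore contribute $O(Y^{-9/8}(x_2-x_1+1))$. So does the replacement of $U$ by $V$ in the first two terms, because $q=O(Y^{-2})$. The first term has been subtracted in the definition of $u$. The second is at most
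$$\frac12\iint|G|^2\,d|V|\,d|V|\le\frac{1+o(1)}{8\operatorname{Re}F}\,Q_\tau(x_1,x_2).$$
This proves (3.7), and with it the inequality $v\ge0$ for $\operatorname{Im}F\ge y_*$.

Now let $(F,E)\in\Omega_0$ with $0<\operatorname{Im}F<y_*$, and put $\beta=\operatorname{Im}E/\operatorname{Im}F$. Consider the harmonic function
$$h(\zeta)=u(\operatorname{Re}F+\zeta,\ \operatorname{Re}E+\beta\zeta),\qquad |\operatorname{Re}\zeta|\le Y^{-1/4},\quad0\le\operatorname{Im}\zeta\le y_*.$$
Its arguments stay in $\Omega$, since $|\beta|\le Y/2$. We have $h\ge0$ on the bottom side of the rectangle, and $h\ge-Q^*/(2F_1)$ on the top side. On the vertical sides, $h\ge-CY^{9/8}$ by (3.3).

Because $y_*=O(Y^{-3/8})$, the harmonic measure of the vertical sides, seen from the imaginary axis, is $O(\exp(-cY^{1/8}))$. As $Q^*\ge Y^{-10/9}$, it follows that $u(F,E)=h(i\operatorname{Im}F)\ge-Q^*/F_1$. $\square$

We shall use two properties of an arbitrary function $v$ that is pluriharmonic near $\Omega_0$ and nonnegative on it. In both, $F,E,E'$ are real.

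First, $v(F+iy,\cdot)$ is nonnegative and harmonic in the disc of radius $Yy/2$ about $E$. Harnack's inequality gives
$$v(F+iy,E')\ge\Bigl(1-\frac{4|E-E'|}{Yy}\Bigr)v(F+iy,E).\tag{3.8}$$

Second, consider the upper half-disc of radius $r$ centred at $F+iy$. For $0<t\le r/2$,
$$v(F+i(y+t),E)\ge\int_{-r}^rp(s)\,v(F+s+iy,E)\,ds,\tag{3.9}$$
where $p\ge0$ is the density of harmonic measure on the diameter. Its total mass is
$$1-\frac4\pi\arctan\frac tr\ge1-\frac{2t}r.$$
If $r=4t$, then $p\ge c/t$ on $[-2t,2t]$, by scaling. In all applications below, the discs and half-discs lie in $\Omega_0$ once $Y$ is large.

## 4. Regular Case

In this section $K=2$ and $\tau=Y^{1/8}$. Let $\nu_F$ be the sum of $\mu_F$ and Lebesgue measure. Its Poisson integral is $\tilde w_\eta=w_\eta+\pi$, and lemma 2.2 holds for $\tilde w_\eta$ as well. Fix a compact interval $I\subset(F_1,F_2)$ and a number $E_0>0$.

**Lemma 4.1.** *Let $\delta=2^{-n-1}$ with $n\in\mathbb N$, and $y_0=8Y^{-3/2+\delta}$. Suppose that $v$ is pluriharmonic near $\Omega_0$ and nonnegative on it, and that $v\le M$ on $\Omega_0\cap\{\operatorname{Im}F=y_*\}$. Then, for large $Y$,*
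$$\int_IdF\int_{[-E_0,E_0]}v(F+iy_0,E)\,d\nu_F(E)\le CM,$$
*with $C$ independent of $Y$ and $v$.*

**Proof.** For $0\le j\le n$, set
$$\eta_j=Y^{-1/2+2^j\delta},\qquad y_j=8\eta_j/Y.$$
Then $\eta_n=1$ and, for large $Y$,
$$2y_j\le y_{j+1}\le\eta_j^3.\tag{4.1}$$
By (3.8), the values of $v(F+iy_j,\cdot)$ at energies at most $\eta_j$ apart are comparable.

Let $I_0=I$ and $I_{j+1}=I_j+[-y_{j+1},y_{j+1}]$. Define
$$\mathcal V_j=\int_{I_j}dF\int_{|E|\le E_0+j+1}v(F+iy_j,E)\,\tilde w_{\eta_j}(F,E)\,dE.$$
Since $\nu_F([E-\eta,E+\eta])\le2\eta\,\tilde w_\eta(F,E)$, the integral in the statement is at most $C\mathcal V_0$.

We claim that $\mathcal V_j\le C\mathcal V_{j+1}$. We first average in the field. By lemma 2.2 and (4.1), the weight $\tilde w_{\eta_j}(F,E)$ is at most a constant times its mean over $[F-y_{j+1},F+y_{j+1}]$. By (3.9), the mean of $v(\cdot+iy_j,E)$ over the same interval is at most $Cv(F+iy_{j+1},E)$. Fubini's theorem gives
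$$\int_{I_j}v(F+iy_j,E)\,\tilde w_{\eta_j}(F,E)\,dF\le C\int_{I_{j+1}}v(F+iy_{j+1},E)\,\tilde w_{\eta_j}(F,E)\,dF.$$

Next we average in the energy. The value $v(F+iy_{j+1},E)$ is at most a constant times its mean over $[E-\eta_{j+1},E+\eta_{j+1}]$. By the semigroup property of the Poisson kernel, the mean of $\tilde w_{\eta_j}$ over this interval is at most
$$C\tilde w_{\eta_j+\eta_{j+1}}(F,E)\le2C\tilde w_{\eta_{j+1}}(F,E).$$
Another application of Fubini's theorem proves the claim.

Finally, $\tilde w_1\le\|\varphi\|^2+\pi$. By (3.9) with $t=y_*-y_n$, the mean of $v(\cdot+iy_n,E)$ over any interval of length $2y_*$ centred in $I_n$ is at most $CM$. Hence $\mathcal V_n\le CM$. As $n$ is fixed, the lemma follows. $\square$

**Theorem 4.2.** *Assume that $V$ satisfies (1.1) and (1.3); for instance, let $V$ be uniformly locally in $L_p$ for some $p>1$. Then, for almost every $F>0$, the spectrum of $H_F$ is purely absolutely continuous and equals $\mathbb R$.*

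**Proof.** We may assume that $\alpha\le1/9$. Let $Y$ be a large power of $2$. Let $B$ run through the dyadic subintervals of $(Y,2Y]$ of length at least $1$. Denote by $u_B$ and $Q_B^*$ the corresponding quantities of section 3, and put
$$v=\sum_B\bigl(u_B+Q_B^*/F_1\bigr).$$
By lemma 3.2, every summand is nonnegative on $\Omega_0$. Intervals of equal length are disjoint, so (1.3) gives $\sum_BQ_B^*\le CY^{-\alpha}\log Y$. By (3.7), lemma 4.1 applies with $M=CY^{-\alpha}\log Y$. We choose $\delta\le\alpha/4$ there.

Let $y=Y^{-3/2-\alpha/4}$. For real $F$ and $E$, we combine (3.4) with Harnack's inequality in the disc of radius $y_0$ about $F+iy_0$:
$$\max_Bu_B(F,E)\le v(F+iy,E)+CY^{-\alpha/4}\le\frac{2y_0}y\,v(F+iy_0,E)+CY^{-\alpha/4}.$$
Here $y_0/y\le8Y^{\alpha/2}$. Let $\mathbb P$ denote the finite measure $dF\,d\nu_F(E)$ on $I\times[-E_0,E_0]$. Lemma 4.1 yields
$$\int\max_Bu_B\,d\mathbb P\le CY^{-\alpha/4}.$$

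Every interval $(Y,x]$ with $x\le2Y$ is a disjoint union of $O(\log Y)$ intervals $B$ and one interval of length less than $1$. From (2.3), (3.2) and the Cauchy–Schwarz inequality, we obtain
$$\int\sup_{Y\le x\le2Y}\Lambda(Y,x)\,d\mathbb P\le CY^{-\alpha/8}\log Y.$$
The right-hand side is summable over the powers of $2$. Therefore $\sup_x\Lambda(x_0,x)<\infty$ for $\mathbb P$-almost every $(F,E)$.

We now apply lemma 2.3 and exhaust the ranges of $F$ and $E$. For almost every $F$, Lebesgue-almost every $E$ lies in the spectrum, so the spectrum is $\mathbb R$. For almost every $F$, we also have $\limsup_{\eta\to0}w_\eta(F,E)<\infty$ for $\mu_F$-almost every $E$. By de la Vallée Poussin's theorem, $w_\eta\to\infty$ almost everywhere with respect to the singular part of $\mu_F$. Hence this part vanishes. It remains to let $\varphi$ run through a countable family with dense linear span. $\square$

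## 5. When can point interactions bind a particle?

If $\sigma>0$, the growth of solutions is no longer negligible, and we cannot afford the constants lost in lemma 4.1. We avoid them by observing that an eigenvalue depends on the field slightly more regularly than lemma 2.2 suggests.

**Lemma 5.1.** *Let $\mathcal F\subset(0,\infty)$ be compact. Suppose that $H_F\psi_F=E(F)\psi_F$ for $F\in\mathcal F$, where $\psi_F\ne0$ is real and the map $F\mapsto(E(F),\psi_F)\in\mathbb R\times L_2(\mathbb R)$ is continuous. Then $E(\cdot)$ extends to a function on $\mathbb R$ with*
$$|E(F)-E(\tilde F)|\le\omega(|F-\tilde F|),\qquad \omega(t)=o(t^{1/3})\quad\text{as }t\to0,\tag{5.1}$$
*where $\omega$ is nondecreasing.*

**Proof.** By compactness, $\epsilon(X)=\sup_{F\in\mathcal F}\int_X^\infty\psi_F^2$ tends to zero. Also, $\int_{-\infty}^x\psi_F\psi_{\tilde F}\ge c$ when $x$ is large and $|F-\tilde F|$ is small. Integrating (2.1) from $-\infty$, we find
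$$c\,|E(F)-E(\tilde F)|\le|W(\psi_F,\psi_{\tilde F})(x)|+|F-\tilde F|\int_{-\infty}^x|t\,\psi_F\psi_{\tilde F}|\,dt.$$
By (2.2), the Wronskian is at most $CX^{-1/2}\epsilon(X)$ at some $x\in[X,2X]$. By lemma 2.1(b), the last integral is at most
$$C\sqrt X+2X\epsilon(\sqrt X)=o(X).$$
The choice $X=|F-\tilde F|^{-2/3}$ gives $|E(F)-E(\tilde F)|=o(|F-\tilde F|^{1/3})$, uniformly on $\mathcal F$.

Thus, for every $\gamma>0$, there is $C_\gamma$ such that $\gamma t^{1/3}+C_\gamma t$ is a modulus of continuity of $E$ on $\mathcal F$. The infimum $\omega$ of these moduli is concave, nondecreasing and $o(t^{1/3})$. The formula $\inf_{\tilde F\in\mathcal F}\{E(\tilde F)+\omega(|F-\tilde F|)\}$ defines the required extension. $\square$

**Lemma 5.2.** *Let $\sigma<\infty$, let $E(\cdot)$ satisfy (5.1), and let $I\subset(0,\infty)$ be a compact interval. Then*
$$\limsup_{X\to\infty}\frac1{\log X}\int_I\Lambda(x_0,X;F,E(F))\,dF\le\sigma^2\int_I\frac{dF}{8F}.$$

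**Proof.** Choose $F_1,F_2$ with $I\subset(F_1,F_2)$. Fix $K\ge2$, $\tau\ge1$ and $M\ge100$. Consider an interval $(x_1,x_2]$ as in section 3 and its function $v=u+Q^*/F_1$. Put
$$y_j=2^j(KY)^{-3/2},\qquad r_j=M2^{j/4}y_j,$$
and let $N$ be the first index with $y_N\ge y_*$. Then $2^N=O(Y)$ and $\sum_{j\le N}r_j=O(Y^{-1/4})$.

Set $I_0=I$ and $I_{j+1}=I_j+[-r_j,r_j]$, and define
$$\mathcal V_j=\int_{I_j}v(F+iy_j,E(F))\,dF.$$
We apply (3.9) with $t=y_j$ and $r=r_j$, change variables, and then apply (3.8):
$$\mathcal V_{j+1}\ge\int_{-r_j}^{r_j}p(s)\int_{I_j}v(F+iy_j,E(F-s))\,dF\,ds\ge\Bigl(1-\frac{2y_j}{r_j}\Bigr)\Bigl(1-\frac{4\omega(r_j)}{Yy_j}\Bigr)\mathcal V_j.$$

The losses are summable. Indeed, $\sum_j2y_j/r_j\le13/M$. By (5.1), uniformly in $j\le N$,
$$\frac{\omega(r_j)}{Yy_j}=o(1)\,\frac{r_j^{1/3}}{Yy_j}=o(1)\,KM^{1/3}\,2^{-7j/12}.$$
It follows that $\mathcal V_0\le(1+C/M+o(1))\mathcal V_N$.

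We estimate $\mathcal V_N$ by (3.7), use $|I_N\setminus I|=o(1)$, and subtract $Q^*|I|/F_1$ from both sides. Since $M$ is arbitrary, the result is
$$\int_Iu(F+iy_0,E(F))\,dF\le Q^*\Bigl(\int_I\frac{dF}{8F}+o(1)\Bigr).$$
As $x_2^{3/2}y_0\le1$, inequalities (3.2) and (3.4) now give
$$\int_I\Lambda(x_1,x_2;F,E(F))\,dF\le C+Q^*\Bigl(\int_I\frac{dF}{8F}+o(1)\Bigr),\tag{5.2}$$
where $C$ is independent of $K$ and $\tau$.

Split $(x_0,X]$ at the points $K^lx_0$, and apply (5.2) to each piece, taking its left endpoint as $Y$. Finitely many initial pieces contribute a bounded amount. The number of pieces is $\log X/\log K+O(1)$, and their values of $Q^*$ add up to at most $Q_\tau(1,X)+O(1)$. For all large $\tau$, the upper limit in the statement is therefore at most
$$\frac C{\log K}+\limsup_{X\to\infty}\frac{Q_\tau(1,X)}{\log X}\int_I\frac{dF}{8F}.$$
Let $K\to\infty$ and then $\tau\to\infty$. $\square$

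**Theorem 5.3.** *Assume that $V$ satisfies (1.1) and that the number $\sigma$ of (1.4) is finite. Then $H_F$ has no eigenvalues for almost every $F>\sigma^2/2$.*

*More generally, for almost every $F>0$, if an eigenfunction of $H_F$ satisfies $\int|x|^s|\psi|^2<\infty$ for some $s\ge0$, then*
$$s\le\frac{\sigma^2}{4F}-\frac12.\tag{5.3}$$

**Proof.** The first statement is the case $s=0$ of the second. For the second, it suffices to treat each rational $s\ge0$ separately.

For $m\in\mathbb N$, let $\mathcal S_m$ be the set of triples
$$(F,E,\phi)\in[1/m,m]\times[-m,m]\times[0,\pi]$$
such that the solution with $(\psi(0),\psi'(0))=(\cos\phi,\sin\phi)$ obeys $\int(1+|x|)^s\psi^2\le m$. This set is compact, by Fatou's lemma. For each $F$ in its projection, select the lexicographically smallest pair $(E,\phi)$. This gives a measurable map $F\mapsto(E(F),\psi_F)$ into $\mathbb R\times L_2(\mathbb R)$.

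Suppose that the claim is false. Then, for some $m$, inequality (5.3) fails on a subset of this projection of positive measure. By Lusin's theorem, that subset contains a compact set $\mathcal F$ of positive measure on which the selected map is continuous. Extend $E(\cdot)$ by lemma 5.1.

For $F\in\mathcal F$, the amplitude of $\psi_F$ at $x_0$ is bounded below. Hence $|\Phi(x)|\ge c\exp(-\Lambda(x_0,x))$. On the other hand, (2.2) gives
$$\frac1X\int_X^{2X}|\Phi|^2\,dx\le CX^{-1/2-s}.$$
By Jensen's inequality, uniformly on $\mathcal F$,
$$\frac1X\int_X^{2X}\Lambda(x_0,x;F,E(F))\,dx\ge\Bigl(\frac14+\frac s2\Bigr)\log X-C.$$

Integrate this over $\mathcal F\cap I$, where $I$ is a compact interval. Since $\Lambda\ge0$, lemma 5.2 implies
$$\Bigl(\frac14+\frac s2\Bigr)|\mathcal F\cap I|\le\sigma^2\int_I\frac{dF}{8F}.$$
Shrinking $I$ to a density point of $\mathcal F$, we find that (5.3) holds at that point. This is a contradiction. $\square$

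## 6. An example

Place at the integers copies of a bounded profile $\Psi$ supported in $[-1,1]$:
$$V_\varepsilon(x)=\sum_ng_n\,\varepsilon^{-\gamma}\,\Psi\Bigl(\frac{x-n}\varepsilon\Bigr).$$
Here $(g_n)$ is any bounded real sequence. The bumps are $\delta$-like for $\gamma=1$ and have the $\delta'$-scaling of [16] for $\gamma=2$. For each fixed $\varepsilon>0$, theorem 4.2 shows that the spectrum is purely absolutely continuous for almost every $F$, however high and narrow the bumps are. The zero-range models behave differently.

Let $\gamma=2$, and suppose that every $g_n\Psi$ is non-resonant in the sense of [16]. The zero-range limit of each bump is then a Dirichlet condition. The resulting model is a direct sum of operators on unit intervals, and it has pure point spectrum in every field.

Now let $\gamma=1$ and $\int\Psi=1$, so that the zero-range model has the potential $\sum g_n\delta(x-n)$. If $g_n=O(n^{-\alpha})$ as $n\to+\infty$ for some $\alpha>0$, this potential is regular and theorem 4.2 still applies. If $g_n\equiv\lambda$, then $\sigma=|\lambda|$, and theorem 5.3 shows that
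$$-\frac{d^2}{dx^2}-Fx+\lambda\sum_{n\in\mathbb Z}\delta(x-n)$$
*has purely continuous spectrum for almost every $F>\lambda^2/2$.* More generally, if $V$ is any periodic measure, then $\sigma^2$ is the sum of the squares of its atoms in one period, divided by the period. In particular, a locally integrable periodic potential has no Wannier–Stark bound states for almost every field.

Finally, the threshold in theorem 5.3 is optimal. Let the $g_n$ be independent, identically distributed and bounded, with mean zero, variance $\lambda^2$ and an absolutely continuous distribution. By [14, theorem 1.3], for each $F<\lambda^2/2$ the spectrum is almost surely pure point. The law of large numbers gives $\sigma=|\lambda|$ almost surely. By Fubini's theorem, there are therefore bounded sequences $(g_n)$ for which $H_F$ has eigenvalues for almost every $F<\sigma^2/2$.
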